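# The $\Phi^4_3$ limit of a Bose gas up to and beyond the critical interaction range $\varepsilon=\lambda^{1/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nam, Zhu and Zhu derived the $\Phi^4_3$ measure from a Bose gas with inverse temperature $\lambda\to0$ and interaction range $\varepsilon\ge\lambda^\eta$, for an unspecified small $\eta$. Liang reached $\eta<1/26$. For the same interactions and chemical potential, we prove Hilbert–Schmidt convergence of all reduced density matrices whenever $\varepsilon\gg\lambda^{1/3}$. This is the threshold: at $\lambda=c\varepsilon^3$ the mass of the limiting measure is shifted by an explicit amount. With a corrected chemical potential, convergence holds for all $\eta<3/8$.

## 1. Introduction

### 1.1 The model

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^3$ and $h=1-\Delta$, with symbol $h(p)=\langle p\rangle^2$. Write $(f,g)=\int\bar fg$. We identify a convolution operator with its kernel. Under an integral sign, products of kernels are pointwise.

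As in [NZZ, L], let $0\le v\in L^1(\mathbb R^3)$ satisfy, for some $\delta_0>0$,
$$\hat v(0)=1,\qquad 0\le\hat v(p)\le C\langle p\rangle^{-3-\delta_0},\qquad |D^j\hat v(p)|\le C\langle p\rangle^{-j}\quad(j=1,2).$$
Let $w$ be the periodization of $\varepsilon^{-3}v(\cdot/\varepsilon)$, so that $\hat w(p)=\hat v(\varepsilon p)$. The Gibbs state on the bosonic Fock space is $\Gamma_\lambda\propto e^{-\mathbb H}$, where
$$\mathbb H=\lambda\sum_i(-\Delta_i-\vartheta)+\lambda^2\sum_{i<j}w(x_i-x_j).$$
Its rescaled density matrices $\gamma^{(k)}_\lambda=k!\lambda^k\Gamma_\lambda^{(k)}$ have kernels $\lambda^k\operatorname{Tr}[a^*_{y_1}\cdots a^*_{y_k}a_{x_k}\cdots a_{x_1}\Gamma_\lambda]$. Put
$$G_s=\frac{s}{e^{sh}-1},\qquad G_0=h^{-1},\qquad r_s=G_s(0),\qquad a_s=\int wG_s .$$

Let $\mu_0$ be the complex Gaussian measure with covariance $h^{-1}$. The Hartree measure is $\nu^\varepsilon_m\propto e^{-\mathcal U_m}\mu_0$, where
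$$\mathcal U_m(u)=\tfrac12\big(:\!|u|^2\!:,\,w*:\!|u|^2\!:\big)-(a_0+\ell_\varepsilon+1-m)\int:\!|u|^2\!: .$$
Here $\ell_\varepsilon=-6b^\varepsilon+2C_1+2C_2$ is the explicit counterterm of [NZZ, (2.12)], and $|\ell_\varepsilon|\le C\log(1/\varepsilon)$. As $\varepsilon\to0$, $\nu_m^\varepsilon$ converges to the $\Phi^4_3$ measure $\nu_m$ with mass parameter $m$ [NZZ, Theorem 2.6]. Write
$$\gamma^{(k)}[\nu]=\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\nu(u).$$

### 1.2 Known results

For fixed $\varepsilon$, the Hartree measure was derived in [LNR] and [FKSS]. The two previous derivations of $\Phi^4_3$ use the chemical potential
$$\vartheta_{\rm cl}(m)=\frac{\zeta(3/2)}{(4\pi)^{3/2}}\lambda^{-1/2}+C_0+a_0+\ell_\varepsilon-m .$$
The constant $C_0$ is such that the first two terms equal $r_\lambda+O(\lambda^{1/2})$ [NZZ, Lemma C.1].

* Nam, Zhu and Zhu [NZZ, Theorem 2.1] treat $\varepsilon\ge\lambda^\eta$ for a small unspecified $\eta$. They prove convergence of $\operatorname{Tr}[f(\lambda a^*(\varphi)a(\varphi))\Gamma_\lambda]$ for trigonometric polynomials $\varphi$ and functions $f$ of growth order at most six. This gives weak convergence of $\gamma^{(k)}_\lambda$ for $k\le6$.
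* Liang [L] proves Hilbert–Schmidt convergence for all $k$ when $\varepsilon=\lambda^\eta$ with $\eta<1/26$. To my knowledge this is the best previous result in three dimensions.

### 1.3 New results

**Theorem 1.** Let $0<\eta<3/8$ and $m\in\mathbb R$. Let $\lambda,\varepsilon\to0$ with $\varepsilon\ge\lambda^\eta$, and suppose that
$$\vartheta=r_\lambda+a_\lambda+\ell_\varepsilon-m+o(1).$$

(a) For every $k\ge1$, $\gamma^{(k)}_\lambda\to\gamma^{(k)}[\nu_m]$ in Hilbert–Schmidt norm.

(b) For every $\varphi\in L^2(\mathbb T)$ and every continuous $f$ of polynomial growth,
$$\operatorname{Tr}[f(\lambda a^*(\varphi)a(\varphi))\Gamma_\lambda]\to\int f(|(\varphi,u)|^2)\,d\nu_m(u).$$

**Corollary 2.** Let $\vartheta=\vartheta_{\rm cl}(m)$, $\varepsilon\to0$ and $\lambda\varepsilon^{-3}\to c\in[0,\infty)$. Then (a) and (b) hold with $\nu_m$ replaced by $\nu_{m-cv(0)/2}$, where $v(0)=(2\pi)^{-3}\int\hat v>0$.

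Thus the main theorem of [NZZ] holds for every $\eta<1/3$, at all orders. The exponent $1/3$ is sharp in the sense that the limit at $\lambda=c\varepsilon^3$ has a different mass parameter. If that theorem held for some $\eta\ge1/3$, then $\nu_m$ would not depend on $m$.

As a by-product, the relative free energy converges for $\eta<1/6$ (Section 7), compared with $\eta<1/26$ in [L]. I do not claim that $3/8$ is optimal.

*Proof of Corollary 2.* The function $q(y)=1/y-1/(e^y-1)$ is bounded on $(0,\infty)$ and $q(0+)=1/2$. Since $\lambda\varepsilon^{-2}\to0$, a Riemann sum gives
$$a_0-a_\lambda=\frac{\lambda}{(2\pi)^3}\sum_p\hat v(\varepsilon p)\,q(\lambda h(p))=\lambda\varepsilon^{-3}\big(\tfrac12v(0)+o(1)\big).$$
Apply Theorem 1 with any $\eta\in(1/3,3/8)$ and mass $m-cv(0)/2$. ∎

### 1.4 Method

A reverse Golden–Thompson inequality replaces the quantum gas by a classical point process, which is a Cox process with particles of weight $\lambda$ tilted by the interaction. We then deform the particle weight $s$ from $\lambda$ to $0$. The derivative of the free energy in $s$ is large, but up to a small error it does not depend on the source terms. Two copies of the gas give access to Hilbert–Schmidt norms.

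Several ingredients are borrowed.

* The Cox description of the free gas goes back to Macchi [M]. Coherent-state representations of this kind are used in [L, DNR].
* The Hubbard–Stratonovich field is used in [FKSS].
* Double commutators control non-commutativity in [LNR].
* Lemma 7 is a crude static version of the Barashkov–Gubinelli method [BG]. Its cubic term is treated as in [OOT, NZZ].
* Lemma 10 is related to the logarithmic trace inequalities of [HP].

For the passage from $\nu_m^\varepsilon$ to $\nu_m$ we rely on the results of [NZZ] stated in Section 2.

## 2. Sources and the classical input

**Conventions.** The parameters run along a sequence as in Theorem 1, and $\varepsilon$ is small. Fix $0<\iota\le1/100$ with $\eta(1+10\iota)<3/8$, and put $K=\varepsilon^{-1-10\iota}$. Then
$$\lambda K^{8/3}\to0,\qquad \delta_\lambda:=\lambda^{1/2}K+\lambda^{3/2}K^4\to0. \tag{2.1}$$
Implicit constants may depend on $v,\eta,m$ and the test function $\varphi$. All estimates are uniform in $\varepsilon,\lambda$ and in the parameter $s\in(0,\lambda]$ used below. Both $\omega=w$ and $\omega=\tilde w:=w*w$ are even and satisfy
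$$\omega\ge0,\qquad\textstyle\int\omega=1,\qquad 0\le\hat\omega(p)\lesssim\langle\varepsilon p\rangle^{-3-\delta_0},\qquad\|\omega\|_\infty\le w_0:=w(0)\lesssim\varepsilon^{-3}.$$

Let $\mathcal X=\mathbb T\times\{1,2\}$. Convolutions and $h$ act on each sheet separately, and $S$ exchanges the sheets. The state $\Gamma_\lambda\otimes\Gamma_\lambda$ lives on the Fock space over $L^2(\mathcal X)$. A *source* is an operator
$$A=tS\quad\text{or}\quad A=t|\varphi\rangle\langle\varphi|,\qquad 0\le t\le\tfrac14,$$
where $\varphi$ is a normalized trigonometric polynomial on the first sheet. For $A=tS$, the quantity $(u,Au)=2t\operatorname{Re}(u_1,u_2)$ is defined as a limit of Fourier truncations in $L^p(\mu_0^{\otimes2})$.

Sections 3–6 prove the following theorem. They use nothing from [NZZ] beyond the bound on $\ell_\varepsilon$.

**Theorem 3.** Under the assumptions of Theorem 1, there is a sequence $m'\to m$ such that, for every source $A$,
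$$\log\operatorname{Tr}\big[e^{\lambda\,d\Gamma(A)}\,\Gamma_\lambda\otimes\Gamma_\lambda\big]-\log\int e^{(u,Au)}\,d(\nu^\varepsilon_{m'})^{\otimes2}\longrightarrow0 .$$

We quote three results of [NZZ], for fixed $m$.

**(I1)** [Theorem 2.6] $\nu_m^\varepsilon\to\nu_m$ weakly on $\mathcal C^{-1/2-\kappa}$, for $\kappa>0$.

**(I2)** [Theorem 6.1] $\sup_\varepsilon\int\exp(\pm\int:\!|u|^2\!:)\,d\nu_m^\varepsilon<\infty$.

**(I3)** [Proposition 6.6, Lemma 6.8, and the lower bounds in the proofs of Theorems 6.1–6.2] Let $P_N$ be their smooth Fourier cutoff, with $N\ge\varepsilon^{-3}$. Realize $P_Nu$, $u\sim\mu_0$, as a Wiener integral $\mathsf W$. The Boué–Dupuis formula reads
$$-\log\mathbb E\, e^{-F(\mathsf W)}=\inf_{\mathsf u}\mathbb E\Big[F(\mathsf W+I(\mathsf u))+\tfrac12\int_0^\infty\|\mathsf u_\tau\|_2^2\,d\tau\Big],$$
where $I(\mathsf u)$ is the shift produced by the adapted drift $\mathsf u$. There is a centered random field $\mathsf Y$ with $\mathbb E\|\mathsf Y\|_2^2\le C$ such that, for every drift,
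$$\mathbb E\Big[\mathcal U_m(\mathsf W+I(\mathsf u))+\tfrac12\int_0^\infty\|\mathsf u_\tau\|_2^2\,d\tau\Big]+\log\mathbb E\,e^{-\mathcal U_m(\mathsf W)}\ge c\,\mathbb E\|I(\mathsf u)+\mathsf Y\|^2_{H^{7/8}}-C .$$
The constants do not depend on $\varepsilon$ or $N$.

In [NZZ], (I2) is also stated with the cutoff. Upper bounds of this kind survive $N\to\infty$ by Fatou's lemma. Indeed, at fixed $\varepsilon$, $\mathcal U_m(P_Nu)$ is uniformly bounded below and converges in $L^1(\mu_0)$.

**Lemma 4.** There is $t_0\in(0,1/4]$ such that, for $0\le t\le t_0$, any $m'\to m$, and any normalized trigonometric polynomial $\varphi$,
$$\int e^{t|(\varphi,u)|^2}d\nu^\varepsilon_{m'}\to\sum_k\frac{t^k}{k!}\big(\varphi^{\otimes k},\gamma^{(k)}[\nu_m]\varphi^{\otimes k}\big),$$
$$\int e^{2t\operatorname{Re}(u_1,u_2)}d(\nu^\varepsilon_{m'})^{\otimes2}\to\sum_k\frac{t^{2k}}{(k!)^2}\big\|\gamma^{(k)}[\nu_m]\big\|_{\rm HS}^2 .$$
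Both series converge.

*Proof.* By (I3), the logarithm of the expectation of $e^{\Phi(P_Nu)}$ in the cutoff Hartree measure is at most
$$C+\sup_{\psi}\mathbb E\big[\Phi(\mathsf W-\mathsf Y+\psi)-c\|\psi\|_{H^{7/8}}^2\big],$$
with the supremum over random fields $\psi$. The field $\mathsf W-\mathsf Y$ is centered and has bounded second moment in $H^{-5/8}$. Hence, for trigonometric polynomials $J$ and a small $c'>0$,
$$\int e^{2\operatorname{Re}(J,u)}d\nu_m^\varepsilon\le Ce^{C\|J\|^2_{H^{-7/8}}},\qquad\int e^{c'\|u\|^2_{H^{-5/8}}}d\nu_m^\varepsilon\le C. \tag{2.2}$$

Take for $J$ a Fourier truncation of $t_1h^{1/8}u_1$, with $t_1>0$ small, and integrate over $u_1$. A phase-invariant complex variable $X$ satisfies $\mathbb Ee^{2t\operatorname{Re}X}=\sum_k t^{2k}\mathbb E|X|^{2k}/(k!)^2$. Therefore
$$\sum_k\frac{t_1^{2k}}{(k!)^2}\big\|(h^{1/16})^{\otimes k}\gamma^{(k)}[\nu_m^\varepsilon](h^{1/16})^{\otimes k}\big\|_{\rm HS}^2\le C. \tag{2.3}$$

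By (I1) and (2.2), the Fourier matrix elements of $\gamma^{(k)}[\nu_m^\varepsilon]$ converge. By (2.3), the convergence holds in Hilbert–Schmidt norm (as also shown in [L]), and $\|\gamma^{(k)}[\nu^\varepsilon_m]\|_{\rm HS}\le Ck!\,t_1^{-k}$.

Take $t_0=\min(t_1,1)/4$. Dominated convergence proves the lemma for $m'=m$, and both integrands are bounded in $L^2$. Finally, (I2) shows that $d\nu^\varepsilon_{m'}/d\nu^\varepsilon_m\to1$ in $L^2(\nu_m^\varepsilon)$. ∎

## 3. The interpolating point process

Fix a source $A$. Let $b(y)=y/(e^y-1)$, so that $b'(0)=-1/2$. A dot denotes $\partial_s$. Put
$$\mathcal C_s=\frac{s}{e^{s(h-A)}-1},\qquad\dot{\mathcal C}_s=b'(s(h-A)),\qquad D=\dot G_s=b'(sh),\qquad\Lambda=D+\tfrac12 .$$
Call a kernel on $\mathcal X^2$, possibly a measure, *tame* if its absolute row and column integrals are $\lesssim1$.

**Lemma 5.**

(a) $|D(x)|\lesssim s^{-3/2}(1+|x|^2/s)^{-3}$.

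(b) The kernels $s^{-1}(\dot{\mathcal C}_s-D)$ and $s^{-1}\Lambda\mathcal C_s$ are tame, and $|(\dot{\mathcal C}_s-D)(x,x)|\lesssim s^{-1/2}$.

(c) Let $P$ be a Fourier multiplier with $|\hat P(p)|\lesssim\min(1,sh(p))$, for example $P=\Lambda$. Then
$$\|P\mathcal C_s\|\lesssim s,\qquad|(PG_s)(0)|\lesssim s^{-1/2},\qquad|(P(\mathcal C_s-G_s))(x,x)|\lesssim s^{1/2}.$$

*Proof.* Suppose $F$ is smooth on $[0,\infty)$ and decays exponentially with all its derivatives. Poisson summation bounds the kernel of $F(-s\Delta)$ by $C_Fs^{-3/2}(1+|x|^2/s)^{-3}$. This gives (a).

For $A=tS$, work on the eigenspaces $S=\pm1$ and use
$$F_1(y)=\frac{b'(y+s\mp st)-b'(y+s)}s,\qquad F_2(y)=\frac{b'(y+s)+\frac12}{y+s}\,b(y+s\mp st).$$
Since $s^{-1}\Lambda\mathcal C_s=F_2(-s\Delta)(1\pm t(h\mp t)^{-1})$, we get (b). Part (c) follows from $\mathcal C_s\le2h^{-1}$, $r_s\lesssim s^{-1/2}$ and $|\mathcal C_s-G_s|\le h^{-2}$.

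For $A$ of rank one, $\mathcal C_s-G_s$ and $s^{-1}(\dot{\mathcal C}_s-D)$ are uniformly bounded matrices on a fixed finite set of Fourier modes. On those modes $P=O(s)$. So this case follows from the case $A=0$. ∎

Define the source-independent quantities
$$\tilde a_s=\int\tilde wG_s,\qquad\alpha_s=\tfrac s2D(0)+(\Lambda G_s)(0),$$
$$\kappa_s=r_s+a_s+\tfrac12sw_0+\beta_s,\qquad\dot\beta_s=2\alpha_s(a_s-\tilde a_s),\qquad\kappa_\lambda=\vartheta+1+\tfrac12\lambda w_0. \tag{3.1}$$
The last equation fixes $\beta_\lambda$. We have $|\alpha_s|\lesssim s^{-1/2}$ and $0\le a_s,\tilde a_s\lesssim\varepsilon^{-1}$. Hence $\beta_s=\ell_\varepsilon+1-m+o(1)$ and $|\kappa_s|\lesssim s^{-1/2}$. Define $m'$ by $\beta_0=\ell_\varepsilon+1-m'$. Then $m'\to m$.

Under $\mathbb E=\mathbb E_s$, let $u$ be the complex Gaussian field on $\mathcal X$ with covariance $\mathcal C_s$. Given $u$, let $n=s\sum_i\delta_{x_i}$, where $\{x_i\}$ is a Poisson process of intensity $|u|^2/s$. Put
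$$W(n)=\tfrac12\big(n-\kappa_s,w*(n-\kappa_s)\big),\qquad\sigma=w*(n-\kappa_s),$$
$$Z_s(A)=\mathbb Ee^{-W},\qquad\langle X\rangle_s=\mathbb E[Xe^{-W}]/Z_s(A).$$
Note that $W\ge0$ and $\sigma\ge-\kappa_s$.

**Lemma 6.** At fixed $\varepsilon$ and $\lambda$, the limit $Z_0(A)=\lim_{s\to0}Z_s(A)$ exists, and
$$\frac{Z_0(A)}{Z_0(0)}\int e^{(u,Au)}d\mu_0^{\otimes2}=\int e^{(u,Au)}d(\nu_{m'}^\varepsilon)^{\otimes2}.$$

*Proof.* Let $(e_j)$ be the real trigonometric orthonormal basis of $L^2(\mathcal X)$. Let $w_j\ge0$, $j\ge1$, be the corresponding eigenvalues of $w$. Then
$$W=\tfrac12\sum_j w_j(e_j,n-\kappa_s)^2,\qquad\sum_j w_j=w_0|\mathcal X|.$$

Realize $u$ as $\mathcal C_s^{1/2}$ applied to a fixed white noise, and put $\mathcal C_0=(h-A)^{-1}$. The variable $(e_j,n-r_s)$ is the sum of three terms:

* a Poisson fluctuation of variance $O(s^{1/2})$;
* the second chaos with kernel $\mathcal C_s^{1/2}e_j\mathcal C_s^{1/2}$;
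* the constant $\operatorname{Tr}e_j(\mathcal C_s-G_s)$.

By dominated convergence, $\mathcal C_s^{1/2}\to\mathcal C_0^{1/2}$ in Schatten $4$-norm and $\mathcal C_s-G_s\to\mathcal C_0-G_0$ in trace norm. So $(e_j,n-r_s)\to(e_j,:\!|u|^2\!:)$ in $L^2$, uniformly in $j$, with Wick ordering relative to $\mu_0$.

Thus $W\to\mathcal U_{m'}(u_1)+\mathcal U_{m'}(u_2)+|\mathbb T|(a_0+\beta_0)^2$ in $L^1$. The Gaussian measure with covariance $\mathcal C_0$ is the normalization of $e^{(u,Au)}\mu_0^{\otimes2}$, which gives the formula. ∎

## 4. A priori estimates

The mean of $W$ is of order $\varepsilon^{-2}$. We show that the tilt by $e^{-W}$ nevertheless costs only $e^{CK}$.

### 4.1 The Gaussian field

For $A=tS$, let $g=\frac12\sum_\pm s/(e^{s(h\pm t)}-1)$. For $A$ of rank one, let $g=G_s$. In both cases we can write $u=u^\circ+f_0$, where:

* $u^\circ$ is Gaussian with covariance at most $2h^{-1}$, and has covariance $g$ on each sheet;
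* $f_0$ is a Gaussian vector of bounded covariance on a fixed finite set of Fourier modes.

Expanding $g$ as a sum of heat kernels, and using $|\hat g-\hat G_s|\le h^{-2}$, we get
$$0\le g(x)\lesssim(|x|+\sqrt s)^{-1},\qquad\|g-G_s\|_\infty\lesssim1 .$$
For $\omega\in\{w,\tilde w\}$ put $\mathsf a_\omega=\int\omega g\lesssim\varepsilon^{-1}$, and define
$$\rho=|u|^2-g(0),\qquad V_\omega(u)=\tfrac12(\rho,\omega*\rho)-\mathsf a_\omega\int\rho-\tfrac12|\mathcal X|\int\omega g^2,$$
$$\theta=\kappa_s-g(0),\qquad\sigma_u=w*\rho-\theta,\qquad M=\|w*|u|^2\|_\infty .$$
By (2.1), $sw_0\lesssim K^{1/3}$ and $\theta=a_s+O(K^{1/3})$. Schur's test shows that the operator $|u|\,w\,|u|$ has norm at most $M$. Hence, for real $F$,
$$\int|u|^2(w*F)^2\le M(F,w*F),\qquad\big(|u|^2F,w*(|u|^2F)\big)\le M\int|u|^2F^2. \tag{4.1}$$

**Lemma 7.** There are functions $R,L\ge0$ of $u$ and a constant $c_0>0$ such that $\mathbb Ee^{c_0R}\lesssim1$, $K+R\le L\lesssim K+R^2$, and, for each fixed $\delta\in(0,1/4]$,
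$$V_w\ge\delta L-2\delta R-C_\delta K, \tag{4.2}$$
$$|V_w|+|V_{\tilde w}|+\Big(\int\rho\Big)^2\lesssim L, \tag{4.3}$$
$$\|u\|_6^2\lesssim s^{-1/2}+R,\qquad\|\sigma_u\|_3+\varepsilon\|\nabla\sigma_u\|_3\lesssim K+R, \tag{4.4}$$
$$M\lesssim s^{-1/2}+K^{3/2}L^{1/2},\qquad\int|u|^2\sigma_u^2\lesssim K^2\|u\|_2^2+M(KL^{1/2}+L). \tag{4.5}$$

*Proof. Step 1: a typical set.* Let $\Delta_j$ be the Littlewood–Paley blocks, $\tau_y$ the translations, and $N=K^{12}$. For a field $z$ put
$$\rho_z=|z|^2-g(0),\qquad\mathcal T=(\omega*\rho_z-\mathsf a_\omega)z,\qquad U_y=z\,\tau_y\bar z-g(y),\qquad U'_y=z\,\tau_yz,$$
and $q(f)=(\operatorname{Re}\bar fz,\omega*\operatorname{Re}\bar fz)$. Consider the following conditions, for both choices of $\omega$ and all $j$.

* (T1) $\|z\|_6^2\lesssim s^{-1/2}$, $\|\Delta_jz\|_\infty\lesssim2^{j(1/2+\iota)}$, and $\|\Delta_j\omega*\rho_z\|_\infty\lesssim2^{j(1+\iota)}\langle\varepsilon2^j\rangle^{-3}$.
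* (T2) $\int\omega(y)(\|\Delta_jU_y\|_\infty+\|\Delta_jU_y'\|_\infty)\,dy\lesssim2^{j(1+\iota)}$.
* (T3) $\|\mathcal T\|_{H^{-1}}^2+V_\omega(z)^2\lesssim K$.
* (T4) $q(f)\lesssim K^{-3}\|f\|_{H^1}^2$ whenever $\hat f$ vanishes on $|p|\le N$.

We check that, with large constants, $z=u^\circ$ satisfies them with probability at least $3/4$.

Since $\sum_ph(p)^{-1}h(p+k)^{-1}\lesssim\langle k\rangle^{-1}$, the $k$-th Fourier coefficients of the stationary fields $\rho_z,U_y,U'_y$ have variance $\lesssim\langle k\rangle^{-1}$. Hypercontractivity and Bernstein's inequality give (T1) and (T2) in expectation, with $\iota/2$ in place of $\iota$.

The third chaos of $\mathcal T$ contributes $\lesssim\sum_k\hat\omega(k)^2\langle k\rangle^{-2}\lesssim K$ to $\mathbb E\|\mathcal T\|^2_{H^{-1}}$. Its first chaos is $z$ acted on by the multiplier
$$\int\omega(y)g(y)(\cos p\cdot y-1)\,dy=O(\min(|p|,K)),$$
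and also contributes $\lesssim K$. The variable $V_\omega(z)$ is centered and has gradient $\mathcal T$. So the Gaussian Poincaré inequality gives $\mathbb EV_\omega(z)^2\lesssim K$.

For (T4), consider $\bar f\mapsto\omega^{1/2}(\bar fz)$ as a map from the modes $|p|>N$ of $H^1$ to $L^2$. Its squared Hilbert–Schmidt norm has mean
$$\lesssim\sum_k\hat\omega(k)\sum_{|p|>N}h(p)^{-1}h(p+k)^{-1}\lesssim w_0N^{-1/2}\lesssim K^{-3}.$$
Markov's inequality and a union bound over $j$ prove the claim.

Choose a compact set $\mathcal A\subset C(\mathcal X)$ of such fields, of probability at least $1/2$. Put
$$\mathcal V_\omega(f)=(|f|^2,\omega*|f|^2),\qquad L_f=K+\|f\|_{H^1}^2+\mathcal V_w(f),$$
$$R=\min_{u-f\in\mathcal A}\|f\|_{H^1}^2,\qquad L=\min_{u-f\in\mathcal A}L_f .$$
By Borell's inequality [B], $u^\circ$ lies within Cameron–Martin distance $x$ of $\mathcal A$ with probability at least $1-e^{-x^2/2}$. This gives $\mathbb Ee^{c_0R}\lesssim1$. Sobolev's inequality gives $L\lesssim K+R^2$.

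*Step 2: expansion.* Let $u=z+f$ with $z\in\mathcal A$. Then
$$\begin{aligned}V_\omega(u)={}&V_\omega(z)+2\operatorname{Re}(f,\mathcal T)+(\omega*\rho_z,|f|^2)+\big[2q(f)-\mathsf a_\omega\|f\|_2^2\big]\\&+2\operatorname{Re}\big((\omega*|f|^2)f,z\big)+\tfrac12\mathcal V_\omega(f).\end{aligned}$$
We have $\|f\|_2^4\lesssim\|\omega*|f|^2\|_2^2\le\mathcal V_\omega(f)\le L_f$. So any product of two translates of $f$ or $\bar f$ has $W^{1,1}$ norm $\lesssim\|f\|_2\|f\|_{H^1}\lesssim L_f^{3/4}$. By (T1), the third term is $O(K^\iota L_f^{3/4})$.

The bracket equals
$$\int\omega(y)\operatorname{Re}\int\big(\bar f\,\tau_yf\,U_y+\bar f\,\tau_y\bar f\,U_y'\big)\,dx\,dy-\tfrac12\int\omega(y)g(y)\|f-\tau_yf\|_2^2\,dy .$$
Let $f_<$ be the projection of $f$ on $|p|\le N$. For $f_<$, this expression is $O(N^\iota L_f^{3/4})$. Here we use (T2), the bound $g(y)\lesssim|y|^{-1}$, and $\|f-\tau_yf\|_2^2\le2|y|\|f\|_2\|\nabla f\|_2$.

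In particular $q(f_<)\lesssim KL_f$. Since $q^{1/2}$ is a seminorm, (T4) gives $|q(f)-q(f_<)|\lesssim L_f/K$. Also $\mathsf a_\omega\|f-f_<\|_2^2\lesssim L_f/K$. Therefore
$$\big|2q(f)-\mathsf a_\omega\|f\|_2^2\big|\lesssim K^{-1/10}L_f. \tag{4.6}$$

For $F=(\omega*|f|^2)f$ we have $\|F\|_1\lesssim L_f^{3/4}$. The inequality $(\omega*|f|)^2\le\omega*|f|^2$ gives
$$\|\nabla F\|_1\le3\mathcal V_\omega(f)^{1/2}\|\nabla f\|_2\le3L_f.$$
By interpolation and (T1), $|(F,z)|\lesssim\|F\|_{B^{1/2+\iota}_{1,1}}\lesssim L_f^{7/8+\iota/4}$. Together with (T3), we obtain
$$\big|V_\omega(u)-\tfrac12\mathcal V_\omega(f)\big|\lesssim K^{1/2}\|f\|_{H^1}+K^{-1/10}L_f .$$
The minimizer defining $R$ now gives (4.2). The minimizer defining $L$ gives (4.3), since $|\int\rho|\lesssim1+\|f\|_{H^1}+\|f\|_2^2$.

*Step 3: the remaining bounds.* Write
$$\sigma_u=(w*\rho_z-\theta)+2w*\operatorname{Re}\bar fz+w*|f|^2 .$$
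By (T1), the first term and $\varepsilon$ times its gradient are $O(K)$ in $L^\infty$. Interpolation between $L^2$ and $L^\infty$ gives
$$\|w*\Delta_jF\|_3\lesssim\langle\varepsilon2^j\rangle^{-2}\|\Delta_jF\|_3 .$$
For $3/p=1+2\iota$ we have $H^1\subset B^{1/2+2\iota}_{p,\infty}$. The Besov product rule and embedding then give $\|\Delta_j(\bar fz)\|_3\lesssim2^{j(1/2+3\iota)}\|f\|_{H^1}$. Summing over $j$,
$$\|\sigma_u\|_3+\varepsilon\|\nabla\sigma_u\|_3\lesssim K+K^{1/2}\|f\|_{H^1}+\|f\|_6^2 .$$
With $H^1\subset L^6$, this proves (4.4).

For the first bound in (4.5), use $\|w*|z|^2\|_\infty\lesssim s^{-1/2}$ and $\|w*|f|^2\|_\infty^2\le w_0\mathcal V_w(f)$. For the second, apply (4.1) to the last two terms of $\sigma_u$ and use (4.6). ∎

### 4.2 The tilted process

Put
$$\overline W=\tfrac12|\mathcal X|\Big(\int wg^2+\theta^2+sw_0g(0)\Big),\qquad Y=\|\sigma\|_3+\|\sigma_u\|_3+\varepsilon\|\nabla\sigma\|_3 .$$
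Then $0\le\overline W\lesssim\varepsilon^{-2}+s^{1/2}K^3=o(K^2)$.

**Proposition 8.**

(a) $\mathbb EW\le\overline W+CK$ and $\mathbb Ee^{-2W}\le e^{-2\overline W+CK}$.

(b) Under $\langle\cdot\rangle_s$, every moment of $Y/K$ and of $s^{1/2}\|u\|_6^2$ is $\lesssim1$.

(c) $\langle L\rangle_s\lesssim K$.

*Proof.* Let $\xi=n-|u|^2$ and $W_u=W(|u|^2)$. Then
$$W=W_u+(\sigma_u,\xi)+\tfrac12(\xi,w*\xi),$$
$$\mathbb E[W\mid u]=W_u+\tfrac12sw_0\|u\|_2^2=\overline W+V_w+O(K^{1/3}L^{1/2}). \tag{4.7}$$
Since $\mathbb EL\lesssim K$, this proves the first half of (a).

For real $F\ge-C/s$, the Poisson Laplace transform gives
$$\log\mathbb E[e^{-(F,\xi)}\mid u]=\int|u|^2\,\frac{e^{-sF}-1+sF}{s}\lesssim s\int|u|^2F^2. \tag{4.8}$$
This applies to bounded nonnegative multiples of $\sigma_u$, since $\sigma_u\ge-\kappa_s$. We also have $M\le\kappa_s+(2w_0W_u)^{1/2}$.

*Case $W_u>K^2$.* For $0<\tau\le1$, convexity gives $W\ge(2\tau-\tau^2)W_u+\tau(\sigma_u,\xi)$. By (4.8) and (4.1),
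$$\mathbb E[e^{-2W}\mid u]\le\mathbb E[e^{-W}\mid u]\le\exp(-\tau W_u+C\tau^2sMW_u).$$
Choose $\tau=c/(1+sM)$ with $c$ small. Since $sK^{5/2}\le1$, we have $1+sM\lesssim W_u/K^2$. So the right side is at most $e^{-c_1K^2}$ for some $c_1>0$.

*Case $W_u\le K^2$.* Now $sM=o(1)$ and $\|u\|_2^2\lesssim s^{-1/2}$. By (4.8) and (4.5),
$$\log\mathbb E[e^{-4(\sigma_u,\xi)}\mid u]\lesssim s^{1/2}K^2+s^{1/2}KL^{1/2}+sK^{5/2}L+sML=o(L). \tag{4.9}$$

Let $\Xi$ be the real Gaussian field on $\mathcal X$ with covariance $w$. Since $e^{-2(\xi,w*\xi)}=\mathbb E_\Xi e^{2i(\Xi,\xi)}$,
$$\mathbb E[e^{-2(\xi,w*\xi)}\mid u]\le\mathbb E_\Xi e^{-\Phi},\qquad\Phi=s^{-1}\int|u|^2(1-\cos2s\Xi).$$
We have $\mathbb E_\Xi\Phi\ge(2sw_0-2s^3w_0^2)\|u\|_2^2$. By (4.1), the Cameron–Martin gradient satisfies $|\nabla\Phi|^2\le16Ms^2\|u\Xi\|_2^2$. The Maurey–Pisier inequality [P] states that
$$\mathbb E_\Xi e^{-(\Phi-\mathbb E_\Xi\Phi)}\le\mathbb E_\Xi e^{\pi^2|\nabla\Phi|^2/8}.$$
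The covariance of $|u|\Xi$ has norm at most $M$ and trace $w_0\|u\|_2^2$. As $sM=o(1)$, the right side is at most $\exp(CMs^2w_0\|u\|_2^2)$. By (4.5) and (2.1),
$$(Ms^2w_0+s^3w_0^2)\|u\|_2^2\lesssim sK^3+s^{3/2}K^4(KL)^{1/2}+s^{5/2}K^6=o(L).$$
Combining this with (4.9) by Cauchy–Schwarz, and using (4.7), we get
$$\mathbb E[e^{-2W}\mid u]\le\exp\big(-2\overline W-2V_w+o(L)\big).$$

Take $\delta=\min(c_0/4,c_1/2,1/4)$ and use (4.2). The two cases give
$$\mathbb E\exp\big(-2(W-\overline W)+\delta\min(L,K^2)\big)\le1+\mathbb Ee^{4\delta R+CK}\le e^{CK}. \tag{4.10}$$
This proves (a). By Jensen's inequality $Z_s(A)\ge e^{-\overline W-CK}$. Hence every event $\mathcal B$ satisfies
$$\langle1_{\mathcal B}\rangle_s\le e^{CK}\,\mathbb P(\mathcal B)^{1/2}. \tag{4.11}$$

For (b) we use the following inequality [RB, Corollary 2]. Let $\Pi$ be a Poisson process with finite intensity $\mathfrak m$. Let $\mathcal Z=\sup_\psi|\int\psi\,d(\Pi-\mathfrak m)|$, over a countable family with $|\psi|\le\mathsf b$ and $\int\psi^2d\mathfrak m\le\mathsf v$. Then
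$$\mathbb P\big(\mathcal Z>2\mathbb E\mathcal Z+C\sqrt{\mathsf vy}+C\mathsf by\big)\le e^{-y}.$$

Let $k$ be $w$ or $\varepsilon\partial_iw$, so that $|\hat k(p)|\lesssim\langle\varepsilon p\rangle^{-2-\delta_0}$. By Hausdorff–Young and $H^{1/2}\subset L^3$,
$$\|k\|_2\lesssim K^{3/2},\qquad\|k\|_3\lesssim K^2,\qquad\|k*F\|_3\lesssim K\|F\|_{3/2}.$$
Fix $x\ge1$ and a field $u$ with $R\le xK$. Then $\|u\|_6^2\lesssim xs^{-1/2}$. By duality, $\mathcal Z=\|k*\xi\|_3$ is a supremum as above, with $\mathsf b\lesssim sK^2$ and $\mathsf v\lesssim sK^2\|u\|_6^2$. Rosenthal's inequality gives
$$\mathbb E[\mathcal Z^3\mid u]\lesssim s^{3/2}\|k\|_2^3\|u\|_3^3+s^2\|k\|_3^3\|u\|_2^2\lesssim(xK)^3 .$$
Taking $y=xK$, we find $\mathcal Z\lesssim xK$ outside conditional probability $e^{-xK}$.

Since $\sigma=\sigma_u+w*\xi$, (4.4) now yields
$$\mathbb P\big(R/K+Y/K+s^{1/2}\|u\|_6^2>Cx\big)\lesssim e^{-cxK}.$$
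With (4.11), this proves (b). It also gives $\langle L^2\rangle_s\lesssim K^4$.

Finally, (4.10) implies $\langle e^{\delta\min(L,K^2)/2}\rangle_s\le e^{CK}$. Hence $\langle\min(L,K^2)\rangle_s\lesssim K$ and $\langle1_{L>K^2}\rangle_s\le e^{-cK^2}$. This proves (c). ∎

## 5. The flow in the particle weight

**Proposition 9.** There is a function $c(s)$, independent of $A$, with $|c(s)|\lesssim s^{-1/2}K^3$ and
$$\partial_s\log Z_s(A)=c(s)+O(s^{-1/2}K+s^{1/2}K^4).$$

*Proof.* Write $\simeq$ for equality up to $O(s^{-1/2}K+s^{1/2}K^4)$. Put
$$\Sigma=|\sigma|+K,\qquad\mathsf d=s^{-1}\big(e^{-s\sigma-s^2w_0/2}-1\big).$$
Since $\sigma\ge-\kappa_s$, we have $|\mathsf d|\lesssim\Sigma$ and $0\le1+s\mathsf d\lesssim1$. The Mecke formula reads
$$\Big\langle\int F(x,n)\,n(dx)\Big\rangle_s=\Big\langle\int|u(x)|^2(1+s\mathsf d(x))F(x,n+s\delta_x)\,dx\Big\rangle_s. \tag{5.1}$$
With $F=1$ and Proposition 8(b), it gives
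$$\langle n(\mathcal X)\rangle_s=\langle\|u\|_2^2\rangle_s+O(s^{1/2}K). \tag{5.2}$$

*Step 1: an auxiliary field.* Let $\chi=i\Xi$, independent of $(u,n)$, and let $\psi=(e^{s\chi}-1)/s$. For $X=X(u,\chi)$ define
$$[\![X]\!]=Z_s^{-1}\,\mathbb E_\Xi\mathbb E\big[Xe^{\int\chi\,d(n-\kappa_s)}\big]=Z_s^{-1}\,\mathbb E_\Xi\mathbb E\big[Xe^{(u,\psi u)-\kappa_s\int\chi}\big].$$
The second form follows by integrating out the Poisson process. Both weights have modulus at most one.

Integrating out $\Xi$ in the first form produces $e^{-W}$. A factor $\chi(x)$ differentiates $e^{-W}$ in the direction $\delta_x$, and a factor $e^{a\chi(x)}$ shifts $n$ by $a\delta_x$. In particular, against any function of $u$, passing from $[\![\cdot]\!]$ to $\langle\cdot\rangle_s$ replaces
$$\chi(x)\ \text{by}\ -\sigma(x),\qquad\chi(x)\chi(y)\ \text{by}\ \sigma(x)\sigma(y)-w(x-y),\qquad\psi(x)\ \text{by}\ \mathsf d(x). \tag{5.3}$$

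Let $\mathcal O_d$ denote any superposition, of bounded total weight, of expressions
$$\chi(x)^l\chi(y)^{d-l}e^{s(a\chi(x)+a'\chi(y))},\qquad a,a'\in[0,1].$$
Taylor's formula gives $\psi=\mathcal O_1$ and
$$\psi=\chi+\tfrac s2\chi^2+s^2\mathcal O_3,\qquad\dot\psi=\tfrac12\chi^2+s\mathcal O_3,\qquad\psi(x)\psi(y)=\chi(x)\chi(y)+s\mathcal O_3. \tag{5.4}$$

Adding $s(a\delta_x+a'\delta_y)$ to $n$ lowers $W$ by at most $2s|\kappa_s|\lesssim1$. It changes $\sigma$ by at most $2sw_0\le K$. So $\mathcal O_d$ is replaced by a quantity bounded by $C(F_d(x)+F_d(y))$, where
$$F_1=\Sigma,\qquad F_2=\Sigma^2+w_0,\qquad F_3=\Sigma^3+w_0\Sigma .$$
The Gagliardo–Nirenberg inequality gives $\|\sigma\|_{9/2}^3\lesssim\varepsilon^{-1}Y^3$. By Proposition 8(b), $\|F_d\|_{3/2}/K_d$ therefore has bounded moments, where $(K_1,K_2,K_3)=(K,K^3,K^4)$. Hölder's inequality now gives, for tame $\mathsf k$ and bounded $k$,
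$$\Big|[\![\textstyle\iint\mathsf k(x,y)\bar u(x)u(y)\mathcal O_d]\!]\Big|\lesssim s^{-1/2}K_d,\qquad\Big|[\![\int k(x)\,\mathcal O_d(x,x)\,dx]\!]\Big|\lesssim\|k\|_\infty K_d. \tag{5.5}$$

*Step 2: differentiation.* Differentiating the Gaussian expectation with respect to its covariance gives
$$\partial_s\log Z_s=[\![\operatorname{Tr}(\dot{\mathcal C}_s\psi)+(u,(\psi\dot{\mathcal C}_s\psi+\dot\psi)u)-\dot\kappa_s\textstyle\int\chi]\!].$$
This is legitimate because $\operatorname{Re}\psi\le0$, $|\psi|\le2/s$, $|\dot\psi|\le\Xi^2$, and $\mathcal C_s$ is $C^1$ in trace norm for $s>0$.

By Lemma 5(b) and (5.5), we may replace $\dot{\mathcal C}_s$ by $D$. We have $D(0)=\dot r_s=O(s^{-3/2})$, and $D$ is tame. So (5.4) and (5.5) give
$$\partial_s\log Z_s\simeq[\![(\dot r_s-\dot\kappa_s)\textstyle\int\chi+\frac s2D(0)\int\chi^2+(u,\chi\Lambda\chi u)]\!]. \tag{5.6}$$
The Gaussian and Poisson contributions have combined into $\Lambda=D+\frac12$, which is small at low frequencies.

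*Step 3: the last term of (5.6).* Write
$$(u,\chi\Lambda\chi u)=\tfrac12(u,\chi^2\Lambda u)+\tfrac12(u,\Lambda\chi^2u)-\tfrac12\iint D(x-y)(\chi(x)-\chi(y))^2\bar u(x)u(y).$$
For an operator $O$ independent of $u$, Gaussian integration by parts gives
$$[\![(u,Ou)]\!]=[\![\operatorname{Tr}(O\mathcal C_s)+(u,O\mathcal C_s\psi u)]\!]. \tag{5.7}$$
Take $O=\chi^2\Lambda$. By Lemma 5(b),(c) and (5.5),
$$[\![(u,\chi^2\Lambda u)]\!]\simeq(\Lambda G_s)(0)\,[\![\textstyle\int\chi^2]\!].$$
By (5.3), $[\![(u,\Lambda\chi^2u)]\!]$ is the complex conjugate of the left side.

In the double integral, $(\chi(x)-\chi(y))^2$ is replaced by $(\sigma(x)-\sigma(y))^2-2(w_0-w(x-y))$. The first part contributes at most
$$\int|D(x)||x|^2dx\ \big\langle\|u\|_6^2\|\nabla\sigma\|_3^2\big\rangle_s\lesssim s^{1/2}K^4 .$$
The second part contributes $\langle(u,Pu)\rangle_s$, where $P(x)=D(x)(w_0-w(x))$. Using (3.1), we arrive at
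$$\begin{aligned}\partial_s\log Z_s\simeq{}&\Big\langle(u,Pu)+(\dot a_s+\tfrac12w_0)\int\sigma\Big\rangle_s\\&+\alpha_s\Big\langle\int\sigma^2+2(a_s-\tilde a_s)\int\sigma\Big\rangle_s-\alpha_sw_0|\mathcal X|.\end{aligned} \tag{5.8}$$

*Step 4: the first line of (5.8).* Let $P'=P-\hat P(0)\,\mathrm{Id}$. Since $P$ is even, Lemma 5(a) gives $|\hat P'(p)|\lesssim w_0\min(1,s|p|^2)$. By (5.7), (5.3) and Lemma 5(c),
$$\langle(u,P'u)\rangle_s=\operatorname{Tr}(P'\mathcal C_s)+\langle(u,P'\mathcal C_s\mathsf d\,u)\rangle_s\simeq\operatorname{Tr}(P'G_s).$$
Here we used $\|P'\mathcal C_s\|\lesssim sw_0$ and $\|\mathsf du\|_2\le\|\mathsf d\|_3\|u\|_6$.

Next, $\dot a_s=\int wD=O(w_0)$, and the choice of $\kappa_s$ produces the cancellation
$$\hat P(0)+\dot a_s+\tfrac12w_0=w_0\big(b'(s)+\tfrac12\big)=O(sw_0).$$
Since $\int\sigma=n(\mathcal X)-\kappa_s|\mathcal X|$, (5.2) shows that the first line is
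$$\simeq\operatorname{Tr}(P'G_s)-(\dot a_s+\tfrac12w_0)\kappa_s|\mathcal X|.$$
This is independent of $A$ and is $O(s^{-1/2}K^3)$.

*Step 5: the second line of (5.8).* As $|\alpha_s|\lesssim s^{-1/2}$, it suffices to show that the expectation there equals a source-independent number of size $O(K^2)$, up to $O(K)$.

We have $\int(\sigma^2-\sigma_u^2)=\int F\,d\xi$ with $F=w*(\sigma+\sigma_u)$. By (5.1),
$$\Big\langle\int(\sigma^2-\sigma_u^2)\Big\rangle_s=s\Big\langle\int|u|^2\mathsf dF\Big\rangle_s+s\tilde w(0)\langle n(\mathcal X)\rangle_s=s\tilde w(0)r_s|\mathcal X|+O(K).$$
The last step uses (5.2), (4.3) and Proposition 8. Also, (5.2) gives $(a_s-\tilde a_s)\langle\int(\sigma-\sigma_u)\rangle_s=O(K)$.

By the definition of $V_{\tilde w}$,
$$\begin{aligned}\int\sigma_u^2+2(a_s-\tilde a_s)\int\sigma_u={}&2V_{\tilde w}+2(\mathsf a_{\tilde w}-\tilde a_s+a_s-\theta)\int\rho\\&+|\mathcal X|\Big(\int\tilde wg^2+\theta^2-2(a_s-\tilde a_s)\theta\Big).\end{aligned}$$
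The coefficient of $\int\rho$ is $O(K^{1/3})$. So the first two terms have expectation $O(K)$, by (4.3) and Proposition 8(c). The last term is $O(K^2)$. It changes by $O(K)$ when $g$ is replaced by $G_s$, because $\|g-G_s\|_\infty\lesssim1$. ∎

Integrating Proposition 9 over $s\in(0,\lambda]$ gives
$$\log\frac{Z_\lambda(A)}{Z_\lambda(0)}=\log\frac{Z_0(A)}{Z_0(0)}+O(\delta_\lambda). \tag{5.9}$$

## 6. From the quantum gas to the point process

**Lemma 10 (reverse Golden–Thompson).** Let $H$ be self-adjoint, with $e^{-rH}$ trace class for all $r>0$. Let $X$ be bounded and self-adjoint, and suppose that $F=e^{X/2}$ and $F^{-1}$ preserve the domain of $H$. Put
$$Z=\operatorname{Tr}e^Xe^{-H},\qquad\mathcal R=H-\tfrac12(FHF^{-1}+F^{-1}HF).$$

(a) $\log Z\le\log\operatorname{Tr}e^{X-H}+Z^{-1}\operatorname{Tr}(e^{-H}F\mathcal RF)$.

(b) If $\mathcal R$ is bounded, then $Z\le\operatorname{Tr}e^{X-H+\mathcal R}$.

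*Proof.* The Araki–Lieb–Thirring inequality [A] gives
$$\operatorname{Tr}(Fe^{-H}F)^r\le\operatorname{Tr}e^{rX}e^{-rH}\qquad(r\ge1),$$
with equality at $r=1$. Differentiate at $r=1$ and set $\varrho=Fe^{-H}F/Z$. Then
$$\log Z+\operatorname{Tr}\varrho\log\varrho\le Z^{-1}\operatorname{Tr}\big[e^X(X-H)e^{-H}\big]=\operatorname{Tr}\varrho\,(X-H+\mathcal R).$$
Both claims follow from the Gibbs variational principle. ∎

From now on $s=\lambda$. On the Fock space over $L^2(\mathcal X)$, put $T=\lambda\,d\Gamma(h)$ and $B=\lambda\,d\Gamma(A)$. Regard $W$ as a multiplication operator, with $n=\lambda\sum_i\delta_{x_i}$. By the value of $\kappa_\lambda$ in (3.1), $\Gamma_\lambda\otimes\Gamma_\lambda\propto e^{-T-W}$. Put
$$Q(A)=\log\operatorname{Tr}e^{B-T-W},\qquad Q_0(A)=\log\operatorname{Tr}e^{B-T}.$$

Diagonalizing $h-A$ gives the Glauber–Sudarshan representation
$$e^{B-T-Q_0(A)}=\mathbb E\,|\Omega_u\rangle\langle\Omega_u|,\qquad\Omega_u=e^{-\|u\|_2^2/2\lambda}\bigoplus_N\frac{(u/\sqrt\lambda)^{\otimes N}}{\sqrt{N!}}. \tag{6.1}$$
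In the state $\Omega_u$, the positions form a Poisson process of intensity $|u|^2/\lambda$. Hence $\operatorname{Tr}e^{B-T}e^{-W}=e^{Q_0(A)}Z_\lambda(A)$.

All operators below conserve the particle number $\mathcal N$, and all except $T$ are bounded on each sector. Trace inequalities are applied sector by sector.

**Proposition 11.** $Q(A)=Q_0(A)+\log Z_\lambda(A)+O(\lambda^{3/2}K^4)$.

*Proof.* The upper bound is the Golden–Thompson inequality. For the lower bound, apply Lemma 10(a) with $H=T-B$ and $X=-W$. Here
$$F\mathcal RF=\tfrac\lambda4|\nabla W|^2e^{-W}-\big(FBF-\tfrac12F^2B-\tfrac12BF^2\big).$$
If $w$ is not smooth, first truncate its Fourier series. On a fixed sector the resulting inequality passes to the limit, since the truncations converge uniformly and in $H^1$.

Sum over the sectors by Jensen's inequality and use (6.1). Then $Q_0(A)+\log Z_\lambda(A)-Q(A)$ is at most
$$\frac\lambda4\langle|\nabla W|^2\rangle_\lambda+\frac1{2Z_\lambda(A)}\,\mathbb E\iint A(x,y)\bar u(x)u(y)\big(F(n+\lambda\delta_x)-F(n+\lambda\delta_y)\big)^2 .$$
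Since $\nabla_iW=\lambda^2\sum_{j\ne i}\nabla w(x_i-x_j)$, formula (5.1) shows that the first term equals
$$\frac{\lambda^2}4\Big\langle\int|u|^2(1+\lambda\mathsf d)|\nabla\sigma|^2\Big\rangle_\lambda\lesssim\lambda^2\big\langle\|u\|_6^2\|\nabla\sigma\|_3^2\big\rangle_\lambda\lesssim\lambda^{3/2}K^4 .$$
The kernel of $A$ is tame, and $|F(n+\lambda\delta_x)-F(n)|\lesssim\lambda\Sigma(x)F(n)$. So the second term is $O(\lambda^{3/2}K^2)$. ∎

**Proposition 12.** $\log\operatorname{Tr}e^Be^{-T-W}=Q(A)+O(\delta_\lambda)$.

*Proof.* The lower bound is the Golden–Thompson inequality. For the upper bound, apply Lemma 10(b) with $H=T+W$ and $X=B$.

As in Lemma 6, write $W=\frac12\sum_j w_jX_j^2$ with $X_j=\lambda\,d\Gamma(e_j)-\kappa_\lambda\int e_j$. Then
$$e^{\pm B/2}X_je^{\mp B/2}=X_j+\lambda^2J_j\pm i\lambda I_j,\qquad J_j=\lambda\,d\Gamma(\mathsf p_j),\quad I_j=\lambda\,d\Gamma(\mathsf q_j),$$
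where
$$\mathsf p_j=\lambda^{-2}\big(\cosh(\tfrac\lambda2\operatorname{ad}_A)-1\big)e_j,\qquad\mathsf q_j=(i\lambda)^{-1}\sinh(\tfrac\lambda2\operatorname{ad}_A)e_j$$
are self-adjoint with norm $\lesssim1$.

The commutator $[A,h]$ is bounded, so $T$ contributes at most $C\lambda^3\mathcal N$ to $\mathcal R$. Using $(X_j+\lambda^2J_j)^2\ge(1-\lambda)X_j^2-\lambda^3J_j^2$, we obtain
$$\mathcal R\le C\lambda^3\mathcal N+\lambda W+C\lambda^3K^3(\lambda\mathcal N)^2+\tfrac12\lambda^2\sum_j w_jI_j^2 .$$
The zero modes of $w$ give $(\lambda\mathcal N-\kappa_\lambda|\mathcal X|)^2\lesssim W$. The operator $I_j$ commutes with $\mathcal N$, and $|I_j|\lesssim\lambda\mathcal N$. Hence
$$(\lambda\mathcal N)^2\lesssim\lambda^{-1}+W,\qquad I_j^2\lesssim\lambda^{-1/2}|I_j|+W.$$
Put $\pi_j=w_j/\sum_lw_l$, and let $c>0$ be a small constant fixed below. Since $\lambda K^2+\lambda^2K^5\lesssim\delta_\lambda$,
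$$\mathcal R\le\frac{C\delta_\lambda}K\,\mathcal Y,\qquad\mathcal Y=K+\frac WK+c\sum_j\pi_j|I_j|.$$
By monotonicity and convexity of $\log\operatorname{Tr}\exp$, it remains to prove that
$$\log\operatorname{Tr}e^{B-T-W+\mathcal Y}\le Q(A)+CK. \tag{6.2}$$

Write the exponent as
$$K+\tfrac12\big(B-T-2(1-K^{-1})W\big)+\tfrac12\sum_j\pi_j\big(B-T+2c|I_j|\big).$$
By Golden–Thompson, Hölder and Proposition 8(a), and since $\overline W\le K^2$,
$$\log\operatorname{Tr}e^{B-T-2(1-1/K)W}\le Q_0(A)-2\overline W+CK.$$

Next, put $k_\pm=(e^{\pm2c\lambda\mathsf q_j}-1)/\lambda$, and choose $c$ so that $\|k_\pm\|\le1/4$. Golden–Thompson and (6.1) give
$$\operatorname{Tr}e^{B-T+2c|I_j|}\le e^{Q_0(A)}\sum_\pm\mathbb Ee^{(u,k_\pm u)}\le e^{Q_0(A)}\sum_\pm e^{\operatorname{Tr}\mathcal C_\lambda k_\pm+\operatorname{Tr}\mathcal C_\lambda^2}.$$
We have $\operatorname{Tr}\mathcal C_\lambda k_\pm=\pm2c\operatorname{Tr}\mathcal C_\lambda\mathsf q_j+O(\lambda^{1/2})$. If $A=tS$, then $A$ commutes with $\mathcal C_\lambda$, so $\operatorname{Tr}\mathcal C_\lambda\mathsf q_j=0$. If $A$ has rank one, then $\mathsf q_j$ has bounded trace norm. In both cases the sum over $\pm$ is $\lesssim1$.

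By convexity, the left side of (6.2) is at most $Q_0(A)-\overline W+CK$. The Peierls–Bogoliubov inequality and Proposition 8(a) give
$$Q(A)\ge Q_0(A)-\mathbb EW\ge Q_0(A)-\overline W-CK.$$
This proves (6.2). ∎

*Proof of Theorem 3.* Propositions 11 and 12 and (5.9) give
$$\log\operatorname{Tr}[e^B\,\Gamma_\lambda\otimes\Gamma_\lambda]=Q_0(A)-Q_0(0)+\log\frac{Z_0(A)}{Z_0(0)}+O(\delta_\lambda).$$
Moreover,
$$e^{Q_0(A)-Q_0(0)}=\frac{\det(1-e^{-\lambda h})}{\det(1-e^{-\lambda(h-A)})}\longrightarrow\int e^{(u,Au)}d\mu_0^{\otimes2}.$$
For $A$ of rank one, this is a finite-dimensional limit. For $A=tS$, the ratio is
$$\prod_p\Big(1-\frac{\sinh^2(\lambda t/2)}{\sinh^2(\lambda h(p)/2)}\Big)^{-1},$$
which tends to $\prod_p(1-t^2/h(p)^2)^{-1}$ by dominated convergence. Lemma 6 finishes the proof. ∎

## 7. Proof of Theorem 1

For a bounded operator $U$, write $\mathbf\Gamma(U)=\bigoplus_NU^{\otimes N}$. This is the normal-ordered exponential of $d\Gamma(U-1)$. Since $\Gamma_\lambda$ conserves the particle number, for normalized $\varphi$ we have
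$$\operatorname{Tr}\big[\mathbf\Gamma(1+\tau\lambda|\varphi\rangle\langle\varphi|)\,\Gamma_\lambda\big]=\sum_k\frac{\tau^k}{k!}\big(\varphi^{\otimes k},\gamma_\lambda^{(k)}\varphi^{\otimes k}\big), \tag{7.1}$$
$$\operatorname{Tr}\big[\mathbf\Gamma(1+\tau\lambda S)\,\Gamma_\lambda\otimes\Gamma_\lambda\big]=\sum_k\frac{\tau^{2k}}{(k!)^2}\big\|\gamma_\lambda^{(k)}\big\|_{\rm HS}^2. \tag{7.2}$$

Fix $t\in[0,t_0]$. For a trigonometric polynomial $\varphi$ and $\tau=(e^{t\lambda}-1)/\lambda$, the left side of (7.1) is the trace in Theorem 3. So (7.1) converges to the first series in Lemma 4.

For (7.2), take $\tau=\tanh(t\lambda)/\lambda$. Then
$$\mathbf\Gamma(1+\tau\lambda S)=(\cosh t\lambda)^{-\mathcal N}e^{t\lambda\,d\Gamma(S)}.$$
The state proportional to $(\cosh t\lambda)^{-\mathcal N}\Gamma_\lambda$ is the Gibbs state with chemical potential $\vartheta+O(\lambda)$, so Theorem 3 applies to it.

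Its normalization lies between $1-\lambda^2\operatorname{Tr}\mathcal N\Gamma_\lambda$ and $1$. The variational principle gives $\operatorname{Tr}[W\,\Gamma_\lambda\otimes\Gamma_\lambda]\le\mathbb EW\lesssim K^2$. Hence $\lambda\operatorname{Tr}\mathcal N\Gamma_\lambda\lesssim\lambda^{-1/2}$, and the normalization tends to $1$. So (7.2) converges to the second series in Lemma 4.

In both cases $\tau\to t$, and the power series have nonnegative coefficients. They are therefore uniformly bounded on the complex disc $|\tau|\le t_0/2$. By Vitali's theorem, every coefficient converges.

Polarization in (7.1) shows that all matrix elements of $\gamma_\lambda^{(k)}$ between trigonometric polynomials converge to those of $\gamma^{(k)}[\nu_m]$. By (7.2), the Hilbert–Schmidt norms converge as well. Weak convergence together with convergence of norms proves (a).

For (b), let $\varphi\in L^2$, with $(\varphi,u)$ defined as a limit in $L^p(\nu_m)$. By (a) and normal ordering, every moment of $\lambda a^*(\varphi)a(\varphi)$ converges to the corresponding moment of $|(\varphi,u)|^2$. By Lemma 4, the $k$-th limiting moment is at most $C^kk!$, so these moments determine the law. This gives convergence in law. The moment bounds give uniform integrability for $f$ of polynomial growth. ∎

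**The free energy.** Let $\theta_s=\kappa_s-r_s$. On one sheet, the renormalized interaction of [NZZ, L] is $\mathbb W=W-\frac12|\mathbb T|\theta_\lambda^2$. We have $|\theta_\lambda^2-\theta_0^2|\lesssim\lambda K^4+\lambda^{1/2}K^2$. Propositions 9 and 11 with $A=0$, and the proof of Lemma 6, therefore give
$$\log\frac{\operatorname{Tr}e^{-T-\mathbb W}}{\operatorname{Tr}e^{-T}}-\log\int e^{-\mathcal U_{m'}}d\mu_0=O(\lambda^{1/2}K^3).$$
By (I2), replacing $m'$ by $m$ costs $o(1)$. If $\eta<1/6$ and $\iota$ is small enough, the right side tends to zero.
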